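\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}

\begin{document}

\title[Conjugacy growth of nilpotent groups]{Conjugacy growth of nilpotent groups and rational points of bounded height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the function counting rational points of bounded height on an arbitrary variety over $\Q$ is the conjugacy growth function of a nilpotent group of class four, up to a power of $n$, a change of scale, and a mild smoothing. We deduce that it is undecidable whether the degree of conjugacy growth of a nilpotent group equals a given integer. Thus the problem of Guba and Sapir on the conjugacy growth of nilpotent groups has no solution analogous to the Bass--Guivarc'h formula. We also show that every real algebraic number, after adding an integer, is such a degree.
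\end{abstract}

\maketitle

\section{Introduction}
\subsection{Conjugacy growth}
Let $\Gamma$ be a group with a finite symmetric generating set $S$ containing the identity. Its conjugacy growth function $c_\Gamma(n)$ is the number of conjugacy classes that meet the ball $S^n$. It is independent of $S$ up to linear rescaling of $n$. If $\Gamma$ is the fundamental group of a compact Riemannian manifold then, with the same ambiguity, $c_\Gamma(n)$ counts the free homotopy classes of closed geodesics of length at most $n$. For a non-decreasing, eventually positive function $\varphi$ put $\deg \varphi = \limsup_{n \to \infty} \log \varphi(n)/\log n$. We call $\delta(\Gamma) = \deg c_\Gamma$ the \emph{degree of conjugacy growth} of $\Gamma$.

If $\Gamma$ is nilpotent, then $|S^n| \asymp n^\Delta$ with $\Delta = \sum_i i \operatorname{rk}(\gamma_i \Gamma/\gamma_{i+1}\Gamma)$, by the theorem of Bass~\cite{Bass} and Guivarc'h~\cite{Guivarch}. Conjugacy growth is more delicate: for the Heisenberg group it has order $n^2 \log n$~\cite{Babenko, GubaSapir}. After recalling these two facts, Guba and Sapir~\cite[Problem~2.5]{GubaSapir} asked for precise estimates of the conjugacy growth functions of finitely generated nilpotent groups. Evetts~\cite{Evetts} obtained them for groups of class two with infinite cyclic derived subgroup, where the answer is $n^a$ or $n^a \log n$ with an explicit integer $a$.

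We prove that there is no effective answer in general, even if a factor $n^{o(1)}$ is tolerated. The reason is that the problem of Guba and Sapir contains the problem of counting rational points on arbitrary varieties.

\subsection{Statement of results}
All the groups constructed below are finitely generated and torsion-free.

\begin{thm} \label{thm:undecidable}
There is an algorithm which, given $\Phi \in \Z[T_1, \dots, T_l]$, returns a finite presentation of a nilpotent group $\Gamma$ of class four and an integer $a$, such that $\delta(\Gamma) = a$ if $\Phi$ has no zero in $\Z^l$ and $\delta(\Gamma) > a$ if it has one.
\end{thm}

By the negative solution of Hilbert's tenth problem~\cite{Matiyasevich}, no algorithm decides whether the degree of conjugacy growth of a nilpotent group of class four equals a given integer. The values of the degree are also very different from those in the Bass--Guivarc'h formula.

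\begin{thm} \label{thm:algebraic}
Let $\theta$ be a real algebraic number. For every sufficiently large integer $a$ there is a nilpotent group $\Gamma$ of class four with $c_\Gamma(n) = n^{a + \theta + o(1)}$.
\end{thm}

Both theorems follow from a general realization theorem. We write $\|\cdot\|$ for the Euclidean norm. If $x \in \PP^l(\Q)$ is represented by the primitive vector $\xi \in \Z^{l+1}$, its height is $H(x) = \|\xi\|$. A \emph{form} on $\PP^{l_1} \times \cdots \times \PP^{l_h}$ is a polynomial with integer coefficients that is homogeneous in each of the $h$ groups of variables.

\begin{dfn} \label{def:datum}
A \emph{counting datum} consists of finite tuples $F, G_1, \dots, G_s$ of forms on $\PP^{l_1} \times \cdots \times \PP^{l_h}$, where $s \geq 0$, and of integers $e_1, \dots, e_s$. Let $X$ be the set of rational points $x = (x_1, \dots, x_h)$ at which the tuple $F$ is zero and none of the tuples $G_j$ is zero. We require that $X \neq \varnothing$. Representing $x$ by primitive vectors $\xi = (\xi_1, \dots, \xi_h)$, put
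$$ N(B) = \sum_{\substack{x \in X \\ H(x_1), \dots, H(x_h) \leq B}} \ \prod_{j=1}^s \gcd (G_j(\xi))^{e_j}. $$
\end{dfn}

If $h = 1$ and all $e_j$ vanish, then $N$ is the usual counting function of a quasi-projective variety. Nonzero exponents allow the points to be weighted, for instance by powers of $H(x_i)^2$.

\begin{thm} \label{thm:main}
Given a counting datum, an integer $\kappa \geq 1$ at least as large as the total degrees of its forms, and an integer $\sigma \geq 1$, one can compute a nilpotent group $\Gamma$ of class four and an integer $a$ such that
\begin{equation} \label{equ:main}
C^{-1} n^a N(C^{-1} n^{1/\kappa}) \leq c_\Gamma(n) \leq C n^a \sup_{D \geq 1} D^{-\sigma} N(D n^{1/\kappa})
\end{equation}
for some $C > 0$ and all large $n$. In particular:
\begin{enumerate}
\item If $\sigma > \deg N$, then $\delta(\Gamma) = a + (\deg N)/\kappa$.
\item If $N(2B) \leq 2^\sigma N(B)$ for all large $B$, then $c_\Gamma(n) \asymp n^a N(n^{1/\kappa})$.
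\end{enumerate}
\end{thm}

Plane cubic curves already give unfamiliar types of growth.

\begin{cor} \label{cor:examples}
\leavevmode
\begin{enumerate}
\item From an elliptic curve over $\Q$ one can compute a nilpotent group $\Gamma$ and an integer $a$ such that $c_\Gamma(n) \asymp n^a (\log n)^{\varrho/2}$, where $\varrho$ is the Mordell--Weil rank.
\item There are a nilpotent group $\Gamma$ and $\varepsilon > 0$ such that each of the inequalities
$$ c_\Gamma(n) \geq \varepsilon n^{\delta(\Gamma)}, \qquad c_\Gamma(n) \leq n^{\delta(\Gamma)} \exp(-\varepsilon \sqrt{\log n}) $$
holds for infinitely many $n$. Hence there are no $\alpha, \beta \in \R$ with $c_\Gamma(n) \asymp n^\alpha (\log n)^\beta$.
\end{enumerate}
\end{cor}

\subsection{The class-two case}
A simpler version of our construction gives groups of class two. These detect the existence of rational points, rather than their number.

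\begin{thm} \label{thm:class.two}
Let $m \geq 1$, let $Y \subseteq \PP^m$ be an intersection of quadrics defined over $\Q$, and let $k \geq m + 2$. One can compute a nilpotent group $\Gamma$ of class two and an integer $a$ such that $c_\Gamma(n) \asymp n^a$ if $Y(\Q) \neq \varnothing$, and $c_\Gamma(n) \ll n^{a - 2k}$ otherwise.
\end{thm}

\begin{cor} \label{cor:class.two}
\leavevmode
\begin{enumerate}
\item An algorithm that computes $\delta(\Gamma)$ up to a bounded additive error, for nilpotent groups $\Gamma$ of class two, would decide Hilbert's tenth problem over $\Q$.
\item There are pairs of nilpotent groups of class two with isomorphic profinite completions whose degrees of conjugacy growth are arbitrarily far apart.
\end{enumerate}
\end{cor}

A negative solution of Hilbert's tenth problem over $\Q$ has been announced in the preprint~\cite{OpenAI}. Granting it, $\delta(\Gamma)$ cannot even be approximated. None of our proofs depends on that preprint.

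\subsection{Overview}
Our approach has a parallel in the work of Moadim-Lesimcha and Schein~\cite{MS}. They study Lie lattices, going back to Grunewald and Segal~\cite{GS}, whose bracket is the pencil $z_1 I + z_2 C_f$, where $C_f$ is the companion matrix of a polynomial $f$. They show that the enumeration of pro-isomorphic subalgebras is governed by the arithmetic of the locus where the bracket degenerates, namely $\operatorname{Spec} \Q[x]/(f)$. They see this by counting layer by layer: the unipotent layer contributes only a power of one parameter, and what remains depends only on the degeneracy locus.

We count conjugacy classes, with an arbitrary intersection of quadrics $Y$ as the degeneracy locus and with the geometry of numbers in place of $p$-adic integration. In Section~\ref{sec:lattices} we build a Lie lattice in which every rational point $\lambda$ of $Y$ gives a large abelian subalgebra. Summing over the other layers leaves a power of a height of $\lambda$, and the remaining conjugacy classes are negligible. A derivation then stretches the word metric in all coordinate directions of $\PP^m$ but one. As a result, all integral points of size at most $n$ on an affine chart of $Y$ contribute equally (Propositions~\ref{pro:upper} and~\ref{pro:lower}).

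Section~\ref{sec:integral} converts a weighted count of rational points into such a count of integral points. Conjugacy growth also sees the points with small denominators, so the conversion has to tolerate them. The eigenlines of $C_f$, which are the degenerate directions of the pencil of~\cite{MS}, reappear in the proofs of Theorem~\ref{thm:algebraic} and Corollary~\ref{cor:class.two}(2).

\subsection{Related work and questions}
\subsubsection{Conjugacy growth}
Hull and Osin~\cite{HullOsin} realized every non-decreasing function of at most exponential growth, up to equivalence, as the conjugacy growth of a finitely generated group. Solvable groups that are not virtually nilpotent have exponential conjugacy growth, by Breuillard and de Cornulier~\cite{BC}. For nilpotent groups, the closest work is~\cite{Evetts} and its continuation by Vandeputte~\cite{Vandeputte25, Vandeputte26}, which concerns twisted conjugacy growth and conjugacy growth series of Heisenberg groups.

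Our degrees may exceed the Hirsch length. The bound by the Hirsch length mentioned in passing in the arXiv version of~\cite{GubaSapir} does not hold in general: the free class-two group of rank four has Hirsch length $10$, and its center alone contributes about $n^{12}$ classes.

\subsubsection{Arithmetic in nilpotent groups}
Du Sautoy~\cite{duSautoy} encoded an elliptic curve in a commutator map, so that subgroup counts detect its points over finite fields. Der\'e and Vandermeersch~\cite{DV} recently realized all rational exponents $\alpha \geq 2$ for a different invariant of class-two groups, the conjugator length function, and related that invariant to Diophantine approximation.

\subsubsection{Undecidability}
The use of divisibility and congruences on an elliptic curve of rank one to recognize integers is borrowed from work on Hilbert's tenth problem; see Poonen~\cite{Poonen}. Garcia-Fritz, Pasten, and Vidaux~\cite{GPV} proved that the existence of rational points subject to height inequalities is undecidable. Theorem~\ref{thm:undecidable} needs a statement about growth rates instead, which we prove directly. The Pell equation in Lemma~\ref{lem:pell} is modeled on R.~M.~Robinson's reduction of Hilbert's tenth problem over $\Q$ to homogeneous equations; see~\cite[\S II.7]{Smorynski}.

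\subsubsection{Questions}
We do not determine all conjugacy growth functions of nilpotent groups. In particular, we do not know whether $\delta(\Gamma)$ can be transcendental, whether the upper limit defining it is always a limit, or whether Theorem~\ref{thm:algebraic} holds in class two or three.

\section{Preliminaries}
Implied constants may depend on all the fixed data, but never on the parameters $n$, $B$, $T$, $D$ or on variables of summation.

\subsection{Lie lattices and balls} \label{sec:balls}
Let $\cL$ be a Lie lattice, that is, a Lie ring that is free of finite rank over $\Z$. Suppose that it is nilpotent of class at most four. The Baker--Campbell--Hausdorff series for the bracket $6[\,\cdot\,,\cdot\,]$ is
$$ x * y = x + y + 3[x,y] + 3[x,[x,y]] + 3[y,[y,x]] - 9[y,[x,[x,y]]], $$
and it makes $\cL$ into a group $\Gamma(\cL)$. This group is a cocompact lattice in $(\cL \otimes \R, *)$. Hence it is finitely generated, torsion-free, and of the same class as $\cL$. A presentation can be computed from the structure constants, using a basis adapted to a central series. Conjugation by $x$ is the map $\exp(6 \operatorname{ad} x)$, and $x$ commutes with $y$ if and only if $[x,y] = 0$.

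Fix a norm on $\cL \otimes \R$, and let $\cB(n)$ be the set of elements of $\cL$ of the form $x_1 + \cdots + x_4$ with $x_i \in \gamma_i(\cL \otimes \R)$ and $\|x_i\| \leq n^i$. By a theorem of Guivarc'h~\cite{Guivarch} (see also~\cite[\S2]{Breuillard}), there is $C \in \N$ such that
\begin{equation} \label{equ:ball.box}
S^n \subseteq \cB(Cn) \quad \text{and} \quad \cB(n) \subseteq S^{Cn} \qquad \text{for all } n \in \N.
\end{equation}
The next lemma is a version of Burnside's counting argument.

\begin{lem} \label{lem:burnside}
In any finitely generated group $\Gamma$, the number of commuting pairs in $S^{3n} \times S^{3n}$ is at least $c_\Gamma(n) |S^n|$.
\end{lem}
\begin{proof}
Let $g \in S^n$. The map $x \mapsto xgx^{-1}$ sends $S^n$ into the intersection of $S^{3n}$ with the class of $g$. If $x_0$ lies in the fiber over $g'$, then right multiplication by $x_0^{-1}$ embeds this fiber in the set of elements of $S^{2n}$ commuting with $g'$. So there are at least $|S^n|$ commuting pairs whose first member is conjugate to $g$. Now sum over the classes.
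\end{proof}

\subsection{Integer solutions of linear equations} \label{sec:linear}
We use three standard facts from the geometry of numbers.
\begin{itemize}
\item[(G1)] If a lattice $\Lambda$ of rank $j$ contains $j$ independent vectors of norm $O(T)$, then it has $\asymp T^j/\det \Lambda$ vectors of norm at most $T$. Every coset of $\Lambda$ has $O(T^j/\det\Lambda)$ such vectors.
\item[(G2)] If $\eta \in \Z^{l+1}$ is primitive, then the lattice $\eta^\perp \subset \Z^{l+1}$ has determinant $\|\eta\|$ and contains $l$ independent vectors of norm at most $\|\eta\|$. Consequently $\langle \eta, \chi \rangle = 1$ has an integer solution with $\|\chi\| \ll \|\eta\|$.
\item[(G3)] The number of primitive sublattices of $\Z^r$ of determinant at most $T$ is $O(T^r)$; see Schmidt~\cite{Schmidt}.
\end{itemize}
For an integer matrix $u$, let $\nu(u,n)$ be the number of integer column vectors $\xi$ with $u\xi = 0$ and $\|\xi\| \leq n$.

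\begin{lem} \label{lem:kernels}
Let $m \geq 1$ and $k \geq m+2$, and put $r = 5k$ and $t = 4k$. Then
\begin{align}
\sum_{\substack{0 \neq b \in \mathrm{M}_{1 \times 2r}(\Z) \\ \|b\| \leq T}} \nu(b,n)^t &\ll n^{2rt - t}\, T^{2r - t} \qquad (0 < T \leq n), \label{equ:rank.one} \\
\sum_{\substack{0 \neq u \in \mathrm{M}_{(m+1) \times r}(\Z) \\ \|u\| \leq n^2}} \nu(u,n)^t &\ll n^{rt - 2}. \label{equ:any.rank}
\end{align}
\end{lem}
\begin{proof}
If $b$ is a positive multiple of the primitive vector $b^*$, then $\nu(b,n) \ll n^{2r-1}/\|b^*\|$ by (G1) and (G2). Each $b^*$ has at most $T/\|b^*\|$ such multiples of norm at most $T$. Since $2r > t+1$, we have $\sum_{\|b^*\| \leq T} \|b^*\|^{-t-1} \ll T^{2r-t-1}$, and~\eqref{equ:rank.one} follows.

Let $u$ be as in~\eqref{equ:any.rank}. Let $\Lambda \subseteq \Z^r$ be the smallest primitive sublattice containing the vectors counted by $\nu(u,n)$, and let $r - j$ be its rank. Then $j \geq \operatorname{rk} u \geq 1$, and $\nu(u,n) \asymp n^{r-j}/\det\Lambda$ by (G1). As $\xi$ runs over the integer vectors of norm at most $n/2$, the vector $u\xi$ takes $O(n^{3j})$ values, because it is determined by $\operatorname{rk} u$ of its coordinates. Taking differences in a largest fiber gives $\nu(u,n) \gg n^{r-3j}$. Hence $\det \Lambda \ll n^{2j}$.

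The rows of $u$ lie in $\Lambda^\perp$, which has rank $j$. So each $\Lambda$ arises from $O(n^{2j(m+1)})$ matrices $u$. By (G3) and $t < r$, the sum of $(\det\Lambda)^{-t}$ over all $\Lambda$ with $\det \Lambda \ll n^{2j}$ is $O(n^{2j(r-t)})$. Therefore the sum in~\eqref{equ:any.rank} is
$$ \ll \sum_{j=1}^r n^{2j(m+1) + (r-j)t + 2j(r-t)} = \sum_{j=1}^r n^{rt - 2j(k - m - 1)} \ll n^{rt-2}. \qedhere $$
\end{proof}

\subsection{An elliptic curve of rank one} \label{sec:elliptic}
Let $E \subset \PP^2$ be the curve $\mathsf{y}^2\mathsf{z} = \mathsf{x}^3 - 2\mathsf{z}^3$, with origin $O = (0:1:0)$. It is classical that $E(\Q)$ is infinite cyclic, generated by $P = (3:5:1)$. If $Q \in E(\Q)$ has primitive coordinates $(\mathsf{x},\mathsf{y},\mathsf{z})$, put $d(Q) = \gcd(\mathsf{x},\mathsf{z})$ and $\mathsf{t}(Q) = -\mathsf{x}/\mathsf{y}$. Thus $d(O) = 0$. For $Q \neq O$ the primitive coordinates are $\pm(\mathsf{x}'d, \mathsf{y}', d^3)$, where $d = d(Q)$ is coprime to $\mathsf{x}'\mathsf{y}'$.

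\begin{lem} \label{lem:elliptic}
There is $\omega > 0$ such that the following hold for all $i, j \in \Z$.
\begin{enumerate}
\item $\log H(jP) = \omega j^2 + O(1)$, and $\log d(jP) = (\omega/3 + o(1)) j^2$ as $|j| \to \infty$.
\item $\gcd(d(iP), d(jP)) = d(\gcd(i,j) P)$.
\item If $Q \neq O$ and the prime $p$ divides $d(Q)$, then $\mathsf{t}(jQ)/\mathsf{t}(Q) \in j + d(Q)\Z_p$.
\end{enumerate}
\end{lem}
\begin{proof}
The first estimate in (1) is the theorem of N\'eron and Tate~\cite[\S VIII.9]{Silverman}. The second follows from Siegel's theorem~\cite[Theorem~IX.3.1]{Silverman}, by which the affine coordinates of $Q$ have absolute value at most $H(Q)^{o(1)}$.

By~\cite[Proposition~VII.2.2]{Silverman}, the parameter $\mathsf{t}$ identifies the kernel of reduction modulo $p$ with the formal group on $p\Z_p$. On this kernel, $\mathsf{t}(Q)$ and $d(Q)$ have the same valuation. Hence, for every prime power $q$, the points with $q \mid d(Q)$ form a subgroup, which gives (2). Multiplication by $j$ in the formal group is given by a series in $j\mathsf{t} + \mathsf{t}^2\Z[[\mathsf{t}]]$, which gives (3).
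\end{proof}

\section{Computation}
\subsection{The Lie lattices} \label{sec:lattices}
Let $m \geq 1$, and let $Y \subseteq \PP^m$ be defined by the equations $\lambda^{\top} Q \lambda = 0$, where $\lambda = (\lambda_0, \dots, \lambda_m)^\top$ and $Q$ runs over a finite set of symmetric integer matrices. Fix $k \geq m+2$, and put $r = 5k$ and $t = 4k$. Let
$$ U = \mathrm{M}_{(m+1) \times r}(\Z), \qquad A = \mathrm{M}_{r \times t}(\Z), \qquad V = U \oplus A. $$
We denote the rows of $u \in U$ by $u_0, \dots, u_m$. A product of two rows means the product of the corresponding linear forms in $r$ variables. For $v = (u,\alpha)$ and $v' = (u',\alpha')$ in $V$, put
\begin{align*}
\beta_{ij}(v,v') &= u_i u'_j - u_j u'_i \qquad (0 \leq i < j \leq m), \\
\beta_Q(v,v') &= u^\top Q u' - u'^\top Q u, \\
\beta_A(v,v') &= u\alpha' - u'\alpha.
\end{align*}
These maps are alternating, so together they define a linear map $\beta$ on $\bigwedge^2 V$. Let $R$ be its kernel, a primitive sublattice. We obtain a Lie lattice
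$$ \cM_Y = V \oplus \big(\textstyle\bigwedge^2 V / R\big) $$
of class two, in which the second summand is central and $[v,v'] = v \wedge v'$.

Write $U = U_0 \oplus U_+$, where $U_0$ corresponds to row $0$ and $U_+$ to the other rows. Let $U_-$ be a second copy of $U_+$, and put $\widetilde{V} = U_- \oplus V$ and
\begin{equation} \label{equ:center}
Z = \textstyle\bigwedge^2 \widetilde{V}/R = \bigwedge^2 U_- \oplus (U_- \otimes V) \oplus \big(\bigwedge^2 V/R\big).
\end{equation}
In the same way, $\widetilde{V} \oplus Z$ is a Lie lattice of class two. Let $\partial$ be the endomorphism of $\widetilde{V}$ that identifies $U_-$ with $U_+$ and kills $V$. It acts on $\bigwedge^2 \widetilde{V}$ by the Leibniz rule and kills $R$, so it defines a derivation of $\widetilde{V} \oplus Z$. Set
$$ \cL_Y = \Z\partial \ltimes (\widetilde{V} \oplus Z). $$
Note that $\partial$ maps $\bigwedge^2 U_-$ injectively into $U_- \otimes U_+$, maps the second summand of~\eqref{equ:center} into the third, and kills the third.

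The variety $Y$ enters through the following lemma.

\begin{lem} \label{lem:commuting}
Suppose that $u, u' \in U$ are linearly independent and that all $\beta_{ij}(v,v')$ and $\beta_Q(v,v')$ vanish. Then $u = \lambda b$ and $u' = \lambda b'$, where $b, b'$ are integer rows and $\lambda$ is a primitive vector representing a point of $Y(\Q)$.
\end{lem}
\begin{proof}
Suppose that $u$ has two independent rows $u_i$ and $u_j$. By unique factorization, $u_i u'_j = u_j u'_i$ implies that $u'_i = c u_i$ for some $c \in \Q$. The equations $u_i u'_l = u_l u'_i$ then give $u' = cu$, a contradiction. So $u$ has rank one, and likewise $u'$. Write $u = \lambda b$ and $u' = \lambda' b'$ with $\lambda, \lambda'$ primitive. As $\beta_{ij}(v,v') = (\lambda_i \lambda'_j - \lambda_j \lambda'_i) bb'$, we may take $\lambda' = \lambda$. Finally $\beta_Q(v,v') = (\lambda^\top Q \lambda)(b^\top b' - b'^\top b)$, and the second factor is nonzero because $b$ and $b'$ are independent.
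\end{proof}

\subsection{Notation} \label{sec:notation}
We write elements of $\cL_Y$ as $(e,y,v,z)$, where $e$ is the coefficient of $\partial$, $y \in U_-$, $v = (u,\alpha) \in V$, and $z \in Z$. Give weight one to $\partial$, $U_-$, $U_0$, and $A$, and weight two to $U_+$. This grades the Lie lattice $\Z\partial \ltimes (\widetilde{V} \oplus \bigwedge^2 \widetilde{V})$, which is generated in weight one. Hence $\gamma_i \cL_Y$ is the image of the part of weight at least $i$. In particular $\cL_Y$ has class at most four. The class is exactly four if $m \geq 2$, since $\beta_{12}$ does not vanish on $\bigwedge^2 U_+$.

Let $Z(n) \subset Z \otimes \R$ be the image of the set of elements of $\bigwedge^2 \widetilde{V} \otimes \R$ whose component of weight $i$ has norm at most $n^i$ for every $i$. After changing the constant in~\eqref{equ:ball.box}, we may take $\cB(n)$ to be the set given by
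\begin{equation} \label{equ:box}
|e|,\ \|y\|,\ \|u_0\|,\ \|\alpha\| \leq n, \qquad \|u\| \leq n^2, \qquad z \in Z(n).
\end{equation}
A linear map on $Z$ has \emph{weight $i$} if it kills the images of the components of all other weights. Such a map is $O(n^i)$ on $Z(n)$.

Choose a basis of $Z$ adapted to the filtration by the subspaces $\gamma_i(\cL_Y \otimes \Q)$. Then $Z(n)$ is comparable to a coordinate box whose sides have lengths among $n^2$, $n^3$, and $n^4$. Thus $|Z \cap Z(n)| \asymp n^\zeta$ for a computable integer $\zeta$. An affine subspace of codimension $j$ contains $O(n^{\zeta - 2j})$ of these points, since $j$ coordinates are determined by the others. Put
$$ \Delta = \zeta + rt + r + 3mr + 1, \qquad a_Y = \zeta + rt + r - 3mr - 2t - 1. $$
Then $|\cB(n)| \asymp n^\Delta$, and $a_Y + \Delta = 2\zeta + 2rt + 2k$. Finally, for a point of $\PP^m(\Q)$ represented by a primitive vector $\lambda$, put
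$$ H_n(\lambda) = \max\{ |\lambda_0|, \|\lambda\|/n \}. $$

\subsection{Upper and lower bounds for conjugacy growth}
In this subsection $\Gamma = \Gamma(\cL_Y)$.

\begin{pro} \label{pro:upper}
Suppose that $Y$ has no rational point with $\lambda_0 = 0$. Then
$$ c_\Gamma(n) \ll n^{a_Y} \Big( n^{-2k} + \sum_{\lambda \in Y(\Q)} H_n(\lambda)^{-6k} \Big). $$
\end{pro}
\begin{proof}
Multiplying $n$ by a constant changes $H_n$ by a bounded factor. By Lemma~\ref{lem:burnside} and~\eqref{equ:ball.box}, it therefore suffices to show that the number of commuting pairs $(e,y,v,z)$, $(e',y',v',z')$ in $\cB(n)$ is
\begin{equation} \label{equ:pairs}
\ll n^{2\zeta + 2rt} \Big( 1 + n^{2k} \sum_{\lambda \in Y(\Q)} H_n(\lambda)^{-6k} \Big).
\end{equation}

Suppose first that $e \neq 0$. The component of the bracket in $Z$ is
$$ e\,\partial z' - e'\,\partial z + (y + v) \wedge (y' + v'), $$
so the other variables determine $\partial z'$. The rank of $\partial$ on $Z$ is at least $\binom{mr}{2}$. Hence there are $O(n^{2\Delta - mr(mr-1)})$ such pairs. Since $r \geq 15$, we have $mr(mr-1) \geq 2r + 6mr + 2$, and this number is $O(n^{2\zeta + 2rt})$. The case $e' \neq 0$ is symmetric.

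Now let $e = e' = 0$. There are $O(n^{2\zeta})$ choices of $(z,z')$, and it remains to count the solutions of $(y+v) \wedge (y'+v') \in R$. There are four cases.

\emph{Case 1: $y$ and $y'$ are not both zero}, say $y \neq 0$. If a nonzero wedge product of two vectors lies in $\bigwedge^2 V$, then both vectors lie in $V$. So $y'+v'$ is a rational multiple of $y+v$, and $\|y'\| \leq n$ leaves $O(n)$ possible ratios. The number of solutions is $O(n^{rt + r + 3mr + 1})$. This is $O(n^{2rt})$, as $t \geq 4m+8$.

In the remaining cases $y = y' = 0$, and the condition is $\beta(v,v') = 0$.

\emph{Case 2: $u = u' = 0$.} There are $O(n^{2rt})$ choices of $(\alpha,\alpha')$.

\emph{Case 3: $u$ and $u'$ are dependent and not both zero}, say $u \neq 0$. Given $u$, there are $O(n^2)$ choices of $u'$ and $O(n^{rt})$ choices of $\alpha$. The equation $u\alpha' = u'\alpha$ then leaves at most $\nu(u,2n)^t$ choices of $\alpha'$. By~\eqref{equ:any.rank}, the total is $O(n^{2rt})$.

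\emph{Case 4: $u$ and $u'$ are independent.} Write $u = \lambda b$ and $u' = \lambda b'$ as in Lemma~\ref{lem:commuting}. By~\eqref{equ:box}, the nonzero row $(b,-b')$ has norm at most $T = 2n/H_n(\lambda)$. The hypothesis on $Y$ gives $H_n(\lambda) \geq 1$, so $T \leq 2n$. The equation $\beta_A(v,v') = 0$ becomes $b\alpha' = b'\alpha$, which leaves at most $\nu((b,-b'),2n)^t$ choices of $(\alpha,\alpha')$. By~\eqref{equ:rank.one}, the contribution of $\lambda$ is
$$ \ll n^{2rt - t}\, T^{2r-t} \ll n^{2rt + 2k} H_n(\lambda)^{-6k}. $$
Adding up the cases gives~\eqref{equ:pairs}.
\end{proof}

\begin{pro} \label{pro:lower}
Let $I(n)$ be the number of $x \in \Z^m$ with $(1:x) \in Y$ and $\|x\| \leq n$. There is $C \in \N$ such that $c_\Gamma(Cn) \gg n^{a_Y} I(n)$ for large $n$.
\end{pro}
\begin{proof}
For $z \in Z$, let $z_-$ be its component in $\bigwedge^2 U_-$. Let $\Omega$ be the set of elements $(0,0,v,z)$ with $v = (\lambda b, \alpha)$, where $\lambda = (1,x)^\top$ for some $x$ counted by $I(n)$, and
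$$ n/2 \leq \|b\| \leq n, \qquad \|\alpha\| \leq n, \qquad z \in Z(n), \qquad \|z_-\| \geq n^2/4. $$
The admissible $z$ include a translate of $Z \cap Z(n/2)$. Hence $|\Omega| \gg I(n) n^{r + rt + \zeta}$. Also $\Omega \subseteq \cB(2n)$. By~\eqref{equ:ball.box} and the definition of $a_Y$, it suffices to show that each $g = (0,0,v,z) \in \Omega$ has $O(n^{1 + 3mr + 2t})$ conjugates in $\Omega$.

Every element of $\Gamma$ has the form $(e\partial) * (0,y',v',z')$. Since $\partial v = 0$, conjugation by this element sends $g$ to $(0,0,v,z^*)$, where
$$ z^* = \exp(6e\partial)(z + 6 z^\circ), \qquad z^\circ = y' \otimes v + v' \wedge v. $$
Suppose that $z^* \in Z(n)$. We bound the number of possibilities for $y'$, for $e$, and for $v' \wedge v \in \bigwedge^2 V/R$, in this order. Together these determine $z^*$.

The projection of $Z$ to $U_- \otimes U_0$ has weight two and sends $z^* - z$ to $6y' \otimes b$. Hence $\|y'\| \ll n$, and there are $O(n^{mr})$ possibilities for $y'$.

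The projection to $U_- \otimes U_+$ has weight three and sends $z^* - z$ to $6 y' \otimes u_+ + 6e\,\partial z_-$, where $u_+$ is the component of $\lambda b$ in $U_+$. The first term is $O(n^3)$, and $\|\partial z_-\| \gg n^2$. Hence $|e| \ll n$. As $\partial$ raises weights by one, $\exp(-6e\partial)$ maps $Z(n)$ into $Z(C'n)$ for a constant $C'$. After enlarging $C'$, we conclude that $z^\circ \in Z(C'n)$.

The element $v' \wedge v$ is determined by $\beta(v,v')$. Write $v' = (\lambda b' + w, \alpha')$, where $b'$ is an integer row and $w \in U_+$. This is possible because $\lambda_0 = 1$. Since $\lambda$ lies on $Y$, the values $\beta_{ij}(v,v')$ and $\beta_Q(v,v')$ depend only on $v$ and $w$. Moreover
$$ \beta_{0j}(v,v') = b\, w_j, \qquad \beta_A(v,v') = \lambda(b\alpha' - b'\alpha) - w\alpha. $$
So $\beta(v,v')$ is determined by $w$ and by the row $b\alpha' - b'\alpha \in \Z^t$.

Extend $\beta$ to $Z$ by zero on the first two summands of~\eqref{equ:center}, so that $\beta(z^\circ) = -\beta(v,v')$. The map $\beta_{0j}$ has weight three. Thus $\|b\|\,\|w_j\| \ll \|b\,w_j\| \ll n^3$, so $\|w\| \ll n^2$, and there are $O(n^{2mr})$ possibilities for $w$. Row $0$ of $\beta_A$ has weight two, and its value is $b\alpha' - b'\alpha$. So there are $O(n^{2t})$ possibilities for this row. Multiplying the four bounds gives the claim.
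\end{proof}

\subsection{From rational points to integral points} \label{sec:integral}
For an affine variety $W$ with fixed coordinates, $D \in \N$, and $T \geq 1$, let $M_W(D,T)$ be the number of points of $W$ all of whose coordinates lie in $D^{-1}\Z \cap [-T,T]$. Let $r_8(j)$ be the number of $y \in \Z^8$ with $\|y\|^2 = j$. Jacobi's formula $r_8(j) = 16 \sum_{i \mid j} (-1)^{i+j} i^3$, valid for $j \geq 1$, shows that
\begin{equation} \label{equ:jacobi}
r_8(j) \asymp (j+1)^3 \qquad (j \geq 0).
\end{equation}
Our first lemma arranges the hypothesis of Proposition~\ref{pro:upper}.

\begin{lem} \label{lem:pell}
Let $W$ be an affine variety given by integral equations of degree at most two in variables $w$. Define $W'$ by adding variables $p$, $q$, and $y \in \A^8$, together with the equations
$$ p^2 - 2q^2 = 1, \qquad \|w\|^2 + \|y\|^2 = p^2. $$
Let $Y$ be obtained by homogenizing all the equations of $W'$ to degree two with a variable $\lambda_0$. Then $Y$ has no rational point with $\lambda_0 = 0$, and $Y(\Q) \neq \varnothing$ if and only if $W(\Q) \neq \varnothing$. Moreover, for a constant $C$,
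$$ M_{W'}(1,CT) \gg T^6 M_W(1,T), \qquad M_{W'}(D,T) \ll D^8 T^6 M_W(D,T). $$
\end{lem}
\begin{proof}
A rational solution with $\lambda_0 = 0$ has $p^2 = 2q^2$. Hence $p = q = 0$, and then $w$ and $y$ vanish too.

The equation $p^2 - 2q^2 = 1$ has an integer solution with $p$ in any given interval $[T',6T']$ with $T' \geq 1$. Since positive rationals are sums of four rational squares, every point of $W(\Q)$ lifts to $W'(\Q)$. Taking $T'$ to be a large constant multiple of $T$ and applying~\eqref{equ:jacobi} gives the lower bound.

For the upper bound, note that $Dp + Dq\sqrt{2} \in \Z[\sqrt{2}]$ has norm $D^2$. There are at most $D^2$ ideals of this norm. The generators of positive norm of one such ideal differ by the units $\pm(3 + 2\sqrt{2})^j$, so $O(1)$ of them have $|p|$ in any given interval $[T',2T']$. Given $w$, $p$, and $q$, there are $O((Dp)^6)$ choices of $y$. Summing over dyadic ranges of $|p| \leq T$ completes the proof.
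\end{proof}

\begin{lem} \label{lem:integral}
Given a counting datum and $\kappa$ as in Theorem~\ref{thm:main}, one can compute an affine variety $W$, defined by integral equations of degree at most two, and integers $a_W, c_W \geq 0$, such that for a constant $C$ we have
$$ M_W(1,CT) \gg T^{a_W} N(T^{1/\kappa}), \qquad M_W(D,T) \ll D^{c_W} T^{a_W} N(CDT^{1/\kappa}). $$
\end{lem}
\begin{proof}
Write $e_j = 6e'_j - e''_j$ with integers $e'_j \geq 1$ and $e''_j \geq 0$. The variables and equations of $W$ come in four groups.
\begin{itemize}
\item[(a)] Take the vectors $\xi_1, \dots, \xi_h$, and one further variable for each monomial of degree between $2$ and $\kappa$ in their coordinates. Impose quadratic equations expressing each such monomial as a smaller one times a coordinate. The forms of the datum have degree at most one in these variables. Impose $F(\xi) = 0$.
\item[(b)] For each $j$, take a scalar $g_j$ and a vector $\eta_j$, and impose $G_j(\xi) = g_j \eta_j$.
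\item[(c)] For each vector $\eta$ in the list $\xi_1, \dots, \xi_h, \eta_1, \dots, \eta_s$, take six vectors $\chi$ with $\langle \eta, \chi \rangle = 1$ and one vector $y \in \A^8$ with $\|y\|^2 = \|\eta\|^2$.
\item[(d)] For each $j$, take $e'_j$ vectors $y \in \A^8$ with $\|y\|^2 = g_j^2 - 1$, and $e''_j$ pairs of scalars $(\tau,\tau')$ with $\tau' = g_j \tau$.
\end{itemize}
Let $l(\eta) + 1$ be the number of coordinates of $\eta$, and put $a_W = 6\sum_\eta l(\eta) + \sum_j e''_j$, where $\eta$ runs over the list in (c).

For the lower bound, let $x \in X$ satisfy $H(x_i) \leq T^{1/\kappa}$ for all $i$. Take the $\xi_i$ primitive and $g_j = \gcd(G_j(\xi))$, so that the $\eta_j$ are primitive. All the variables in (a) and (b) are then $O(T)$. We count integral choices of the other variables that are bounded by $CT$, with $C$ large.

By (G1) and (G2), there are $\gg T^{l(\eta)}/\|\eta\|$ choices of each $\chi$. By~\eqref{equ:jacobi}, there are $\gg \|\eta\|^6$ choices of the vector $y$ in (c). So each $\eta$ contributes $\gg T^{6l(\eta)}$. In (d) there are $\gg g_j^6$ choices of each $y$ and $\gg T/g_j$ choices of each pair, which gives $\gg T^{e''_j} g_j^{e_j}$. Multiplying these and summing over $x$ proves the lower bound.

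For the upper bound, consider a point counted by $M_W(D,T)$. Each $\eta$ in (c) is nonzero, so $\eta = \rho_\eta \eta^*$ with $\eta^*$ primitive and $\rho_\eta \in \Q_{>0}$. The equation $\langle D\eta, D\chi \rangle = D^2$ shows that the integer $D\rho_\eta$ divides $D^2$. Thus there are at most $D^2$ possibilities for $\rho_\eta$, and its numerator and denominator both divide $D$.

The equations in (d) force $|g_j| \geq 1$, so $G_j(\xi) \neq 0$. By homogeneity, $\xi^* = (\xi_1^*, \dots, \xi_h^*)$ represents a point $x \in X$. The $\kappa$-th powers of the coordinates of $\xi$ are among the variables, so $H(x_i) \leq CDT^{1/\kappa}$. The point $x$ and the numbers $\rho_\eta$ determine the variables in (a) and (b) up to signs.

Each entry of $G_j(\xi)$ is the corresponding entry of $G_j(\xi^*)$ times a positive rational number whose numerator and denominator divide $D^\kappa$. The vector $G_j(\xi)$ is $|g_j| \rho_{\eta_j}$ times a primitive vector. Comparing valuations at each prime, we get
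\begin{equation} \label{equ:gcd}
D^{-\kappa-1} \leq |g_j|/\gcd(G_j(\xi^*)) \leq D^{\kappa+1}.
\end{equation}

It remains to count the variables in (c) and (d). Each $D\chi$ lies in a fixed coset of $(\eta^*)^\perp$, and both $\|D\chi\|$ and $\|\eta^*\|$ are $O(DT)$. By (G1) and (G2), there are $O((DT)^{l(\eta)}/\|\eta^*\|)$ choices of $\chi$. The vector $y$ in (c) has $r_8(D^2\|\eta\|^2) \ll D^{12}\|\eta^*\|^6$ possible values. In (d), each $y$ has $O(D^6 g_j^6)$ possible values. Each pair has $O(DT/|g_j|)$ possible values, because $|g_j| \leq T$.

In the product of these bounds the factors $\|\eta^*\|$ cancel. By~\eqref{equ:gcd}, the number of points lying over $x$ is
$$ \ll D^{c_W} T^{a_W} \prod_j \gcd(G_j(\xi^*))^{e_j}, $$
where $c_W = \sum_\eta (6l(\eta) + 14) + \sum_j \big(6e'_j + e''_j + (\kappa+1)|e_j|\big)$. Summing over $x$ proves the upper bound.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
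Let $W$ be given by Lemma~\ref{lem:integral}, and let $W'$ and $Y \subseteq \PP^m$ be given by Lemma~\ref{lem:pell}. Put $c = c_W + a_W + 14$, and choose $k \geq m+2$ with $6k \geq c + 2\sigma + 2$. Let
$$ \Gamma = \Gamma(\cL_Y), \qquad a = a_Y + a_W + 6. $$
All these steps are effective, and $\Gamma$ has class four because $m \geq 2$. The lower bound in~\eqref{equ:main} follows from Proposition~\ref{pro:lower} and the lower bounds in the two lemmas.

For the upper bound, represent a point of $Y(\Q)$ by a primitive vector $\lambda$ with $\lambda_0 > 0$. Let $D$ be the least multiple of $\lambda_0$ that is at least $\|\lambda\|/n$. Then $D \leq 2H_n(\lambda)$, and the corresponding point of $W'$ is counted by $M_{W'}(D,Dn)$. Hence
$$ \sum_{\lambda \in Y(\Q)} H_n(\lambda)^{-6k} \ll \sum_{D=1}^\infty D^{-6k} M_{W'}(D,Dn) \ll n^{a_W + 6} \sum_{D=1}^\infty D^{c - 6k} N(CD^2 n^{1/\kappa}), $$
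where we may assume $C \geq 1$. Let $N^*(B) = \sup_{D \geq 1} D^{-\sigma} N(DB)$, the supremum being over real $D$. Then $N(CD^2B) \leq (CD^2)^\sigma N^*(B)$. By the choice of $k$, the last sum over $D$ is $O(N^*(n^{1/\kappa}))$. Since $X \neq \varnothing$, we also have $n^{-2k} \ll N^*(n^{1/\kappa})$. Proposition~\ref{pro:upper} now gives~\eqref{equ:main}.

If $\deg N < \alpha \leq \sigma$, then $N(B) \ll B^\alpha$, and therefore $N^*(B) \ll B^\alpha$. This proves (1). Under the hypothesis of (2), both $N^*(B)$ and $N(B/C)$ are $\asymp N(B)$, which proves (2). \qed

\begin{rem} \label{rem:sigma}
Each greatest common divisor in Definition~\ref{def:datum} lies between $1$ and $O(B^\kappa)$. Hence $\deg N \leq \sum_i (l_i + 1) + \kappa \sum_j |e_j|$, and an integer $\sigma > \deg N$ can be computed from the datum.
\end{rem}

\subsection{Proof of Theorem~\ref{thm:undecidable}}
We use the curve $E$ of Section~\ref{sec:elliptic}. Let $(\mathsf{x}_i : \mathsf{y}_i : \mathsf{z}_i)$, for $0 \leq i \leq l$, be the coordinates on $(\PP^2)^{l+1}$, and let $F$ consist of the equations of $E^{l+1}$. Choose an integer $\mu \geq \max\{1, \deg\Phi\}$. Then
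$$ \widetilde{\Phi} = (\mathsf{x}_0 \mathsf{y}_1 \cdots \mathsf{y}_l)^\mu\, \Phi\Big( \frac{\mathsf{x}_1 \mathsf{y}_0}{\mathsf{x}_0 \mathsf{y}_1}, \dots, \frac{\mathsf{x}_l \mathsf{y}_0}{\mathsf{x}_0 \mathsf{y}_l} \Big) $$
is a form. Complete $F$ to a counting datum by setting
\begin{align*}
G_1 &= (\widetilde{\Phi}, \mathsf{x}_0^{\mu+1}, \mathsf{z}_0^{\mu+1}), & e_1 &= 1, \\
G_2 &= (\mathsf{x}_0, \mathsf{z}_0), & e_2 &= -\mu - 2, \\
G_3 &= (\mathsf{x}_0, \mathsf{z}_0, \dots, \mathsf{x}_l, \mathsf{z}_l), & e_3 &= 2.
\end{align*}
The set $X$ consists of the points $(j_0P, \dots, j_lP)$ with $j_0 \neq 0$. Put $j' = \gcd(j_0, \dots, j_l)$, $d = d(j_0P)$, and $d' = d(j'P)$. By Lemma~\ref{lem:elliptic}(2), such a point is counted with the weight
$$ \mathrm{wt} = \frac{\gcd(\widetilde{\Phi}, d^{\mu+1})}{d^\mu} \Big( \frac{d'}{d} \Big)^2. $$

Suppose that $j_0$ does not divide all the $j_i$. Then $j' \leq |j_0|/2$. Since $d'^3 \leq H(j'P)$, Lemma~\ref{lem:elliptic}(1) gives
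$$ \log \mathrm{wt} \leq 2\log d' - \log d \leq \Big( \frac{\omega}{6} - \frac{\omega}{3} + o(1) \Big) j_0^2 + O(1). $$
So the weights of these points are bounded.

Suppose instead that $j_i = m_i j_0$ for all $i \geq 1$, with $\mathbf{m} = (m_1, \dots, m_l) \in \Z^l$. Then $d' = d$. Let $p$ be a prime dividing $d$. It divides every $d(j_iP)$, so all the $\mathsf{y}_i$ are $p$-adic units, and so is $\mathsf{x}_0/d$. The $i$-th argument of $\Phi$ in the definition of $\widetilde{\Phi}$ is $\mathsf{t}(j_iP)/\mathsf{t}(j_0P)$, which lies in $m_i + d\Z_p$ by Lemma~\ref{lem:elliptic}(3). Hence $\widetilde{\Phi}/d^\mu$ is a $p$-adic unit times an element of $\Phi(\mathbf{m}) + d\Z_p$. As this holds for every $p \mid d$, we obtain
\begin{equation} \label{equ:weight}
\mathrm{wt} = \gcd(\Phi(\mathbf{m}), d).
\end{equation}

The points contributing to $N(B)$ satisfy $|j_i| \ll \sqrt{\log B}$ for all $i$. If $\Phi$ has no integer zero, then~\eqref{equ:weight} is at most $|\Phi(\mathbf{m})| \ll (\log B)^{\mu/2}$. In this case $1 \ll N(B) \ll (\log B)^{(l + 1 + \mu)/2}$, and $\deg N = 0$.

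If $\Phi(\mathbf{m}) = 0$, then for each $j \geq 1$ the point $(jP, m_1jP, \dots, m_ljP)$ has weight $d(jP)$. Letting $j \to \infty$ and applying Lemma~\ref{lem:elliptic}(1), we find
$$ \deg N \geq \frac{1}{3\max\{1, m_1^2, \dots, m_l^2\}} > 0. $$
The theorem follows from Theorem~\ref{thm:main}(1) and Remark~\ref{rem:sigma}. \qed

\subsection{Proof of Theorem~\ref{thm:algebraic}}
Let $f \in \Q[x]$ be the minimal polynomial of $\theta$, of degree $d$, and let $C_f$ be its companion matrix. Choose rational numbers $\tau, \tau'$ with $\theta < \tau < \tau'$ such that $f$ has no root in $(\theta,\tau']$. For $y \in \R^d$ and $1 \leq i,j \leq d$ put
$$ \rho(y) = y^\top C_f y, \qquad \mu_{ij}(y) = y_i (C_f y)_j - y_j (C_f y)_i. $$
Let $\pi(y)$ be the maximum of $\rho(y) - \tau\|y\|^2$ and all the $\mu_{ij}(y)$. Since $\mu_{ji} = -\mu_{ij}$, we have $\pi \geq |\mu_{ij}|$. We claim that there is $K > 0$ with
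\begin{equation} \label{equ:penalty}
\rho(y) \leq \theta \|y\|^2 + K\pi(y) \qquad \text{for all } y \in \R^d.
\end{equation}

We may assume that $\|y\| = 1$, so that $\rho = \rho(y)$ is bounded. The $j$-th coordinate of $(C_f - \rho)y$ is $\sum_i y_i \mu_{ij}(y)$, which is $O(\pi(y))$. Now $f(C_f) = 0$, and $f(x) - f(\rho)$ is divisible by $x - \rho$, so $|f(\rho)| = \|(f(C_f) - f(\rho))y\| \ll \pi(y)$. If $\theta \leq \rho \leq \tau'$, then $\rho - \theta \ll |f(\rho)|$, because $\theta$ is a simple root and the only root in this interval. If $\rho > \tau'$, then $\pi(y) \geq \tau' - \tau$. If $\rho < \theta$, there is nothing to prove. This establishes~\eqref{equ:penalty}.

Choose a rational $\varepsilon > 0$ so small that the quadratic forms
$$ \|y\|^2 + \varepsilon\mu_{ij}(y) \quad (1 \leq i,j \leq d), \qquad \|y\|^2 + \varepsilon(\rho(y) - \tau\|y\|^2) $$
are positive definite. Call them $q_1, \dots, q_h$, where $q_1 = \|y\|^2$ corresponds to $i = j = 1$. Their maximum is $\Psi = \|y\|^2 + \varepsilon\pi$. Let $M$ be an integer with $(M + \theta)\varepsilon \geq K$, and put $q_0 = M\|y\|^2 + \rho$. By~\eqref{equ:penalty},
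\begin{equation} \label{equ:optimum}
q_0(y) \leq (M + \theta)\Psi(y).
\end{equation}
Equality holds on the eigenline of $C_f$ for $\theta$, where $\pi$ vanishes. Note also that $q_0 = \sum_{i \geq 1} c_i q_i$ for some $c_i \in \Q$.

Choose $L \in \N$ such that each $Lq_i$, for $i \geq 1$, is a sum of squares of integral linear forms. For $Lq_1$ we use the coordinates, each repeated $L$ times. An integral linear form defines a homomorphism $E^d \to E \subset \PP^2$. Combining the homomorphisms that belong to $q_i$ by the Segre embedding, we get a morphism $\psi_i \colon E^d \to \PP^{l_i}$. Heights are multiplicative under the Segre embedding, so Lemma~\ref{lem:elliptic}(1) gives
$$ \log H(\psi_i(y_1P, \dots, y_dP)) = \omega L q_i(y) + O(1) \qquad (y \in \Z^d). $$
Since $\psi_1$ is a closed embedding, so is $(\psi_1, \dots, \psi_h)$. Let $F$ be a tuple of forms defining its image, whose rational points thus correspond to the vectors $y \in \Z^d$.

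Choose $\kappa \geq 2$ that bounds the degrees in $F$ and makes all the numbers $e_i = \kappa c_i/2$ integral. Let $G_i$ be the single form $\|\xi_i\|^2$. For this counting datum, the point corresponding to $y$ has weight $\asymp \exp(\kappa\omega L q_0(y))$, and the largest of its heights is $\asymp \exp(\omega L \Psi(y))$.

The sum $N(B)$ has $O((\log B)^{d/2})$ terms, and by~\eqref{equ:optimum} each is $O(B^{\kappa(M+\theta)})$. For a lower bound, take $y^*$ on the eigenline with $\omega L\Psi(y^*) = \log B - C\sqrt{\log B}$, and round it to $y \in \Z^d$. Rounding changes $\Psi$ and $q_0$ by $O(\sqrt{\log B})$. If the constant $C$ is large enough, then $y$ contributes to $N(B)$, with weight at least $B^{\kappa(M+\theta)}\exp(-O(\sqrt{\log B}))$.

Thus $N(B) = B^{\kappa(M+\theta) + o(1)}$. By~\eqref{equ:main} with $\sigma > \kappa(M+\theta)$, there are a group $\Gamma$ of class four and an integer $a'$ such that $c_\Gamma(n) = n^{a' + M + \theta + o(1)}$. Replacing $\Gamma$ by $\Gamma \times \Z^j$ adds $j$ to the exponent. \qed

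\subsection{Proof of Corollary~\ref{cor:examples}}
For (1), take a Weierstrass cubic with no weights, and $\kappa = 3$. The canonical height is a positive definite quadratic form on the real span of the Mordell--Weil group. Hence $N(B)$ is asymptotic to a positive multiple of $(\log B)^{\varrho/2}$, and Theorem~\ref{thm:main}(2) applies with $\sigma = 1$.

For (2), take the curve $E$ with the weight $H(x)^2$, and let $\kappa = 3$ and $\sigma = 4$. By Lemma~\ref{lem:elliptic}(1), the sum $N(B)$ is comparable to its largest term. So $N(B) \ll B^2$, while $N(B) \geq B^2$ whenever $B = H(jP)$. By~\eqref{equ:main}, we have $\delta(\Gamma) = a + 2/3$, and the first inequality holds infinitely often.

Now let $B = \exp(\omega(j^2 + j))$ with $j$ large. If $D \leq c\exp(\omega j)$ for a small constant $c > 0$, then only the points $iP$ with $|i| \leq j$ contribute to $N(DB)$. Hence $N(DB) \ll B^2\exp(-2\omega j)$. For larger $D$ we have $D^{-4}N(DB) \ll D^{-2}B^2 \ll B^2\exp(-2\omega j)$. Taking $n = \lfloor B^3 \rfloor$ in~\eqref{equ:main} gives the second inequality, because $j \asymp \sqrt{\log n}$. \qed

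\subsection{Proof of Theorem~\ref{thm:class.two}}
Let $\Gamma = \Gamma(\cM_Y)$. Now all of $V$ has weight one, and $\cB(n)$ is given by $\|u\|, \|\alpha\| \leq n$ and $\|z\| \leq n^2$. Put
$$ \zeta = 2\operatorname{rk}\big(\textstyle\bigwedge^2 V/R\big), \qquad \Delta = \zeta + rt + r + mr, \qquad a = \zeta + rt + r - mr - 2t. $$
As before, $|\cB(n)| \asymp n^\Delta$ and $a + \Delta = 2\zeta + 2rt + 2k$.

The commuting pairs fall under Cases 2--4 of the proof of Proposition~\ref{pro:upper}. In Case 4, the bounds $\|u\|, \|u'\| \leq n$ allow us to take $T = 2n/H(\lambda) \leq 2n$, with no hypothesis on $Y$. Therefore
$$ c_\Gamma(n) \ll n^a \Big( n^{-2k} + \sum_{\lambda \in Y(\Q)} H(\lambda)^{-6k} \Big). $$
The sum converges since $6k > m+1$. This gives both upper bounds.

Suppose that $Y(\Q) \neq \varnothing$. The construction of $\cM_Y$ is compatible with the action of $\mathrm{GL}_{m+1}(\Z)$, so we may assume that $\lambda = (1,0,\dots,0)^\top$ lies on $Y$. Consider the $\gg n^{r + rt + \zeta}$ elements $(v,z) \in \cB(n)$ with $v = (\lambda b, \alpha)$ and $\|b\| \geq n/2$. A conjugate $(v, z + 6v' \wedge v)$ that lies in $\cB(n)$ satisfies $\|\beta(v,v')\| \ll n^2$. In the notation of the proof of Proposition~\ref{pro:lower}, it is determined by $w$ and $b\alpha' - b'\alpha$, which are now $O(n)$ and $O(n^2)$ respectively. So there are $O(n^{mr + 2t})$ such conjugates, and $c_\Gamma(n) \gg n^a$. \qed

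\subsection{Proof of Corollary~\ref{cor:class.two}}
By introducing variables for monomials, any polynomial equation can be turned into an equivalent system of degree at most two. Part (1) now follows from Lemma~\ref{lem:pell} and Theorem~\ref{thm:class.two}, with $k$ larger than the permitted error.

For (2), let $f \in \Z[x]$ be monic and separable of degree $m+1$, and put $K_f = \Q[x]/(f)$. Identify the maximal order of $K_f$ with $\Z^{m+1}$. Let $C'_f$ be the matrix of multiplication by $x$; it is conjugate to $C_f$ over $\Q$. Let $Y_f \subset \PP^m$ be defined by the $2 \times 2$ minors of the matrix $(\lambda, C'_f\lambda)$. Its points are the eigenlines of $C'_f$, so $Y_f(\Q) \neq \varnothing$ if and only if $f$ has a rational root.

Over $\overline{\Q}_p$, these minors span the same space as the products $\phi(\lambda)\phi'(\lambda)$, where $\phi$ and $\phi'$ are distinct algebra homomorphisms $K_f \otimes \Q_p \to \overline{\Q}_p$. The module $R \otimes \Z_p$ depends on the quadrics only through their span. Hence the Lie ring $\cM_{Y_f} \otimes \Z_p$ depends only on $k$ and on the algebra $K_f \otimes \Q_p$. The same is true of the group $(\cM_{Y_f} \otimes \Z_p, *)$. This is the pro-$p$ completion of $\Gamma(\cM_{Y_f})$, because the $p^i$-th powers in $\Gamma(\cM_{Y_f})$ form the subgroup $p^i\cM_{Y_f}$.

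Now take
$$ f_1 = (x^2 - 13)(x^2 - 17)(x^2 - 221), \qquad f_2 = x(x-1)(x^4 - 60x^2 + 16), $$
so that $K_{f_2} \simeq \Q \times \Q \times \Q(\sqrt{13},\sqrt{17})$. For every prime $p$, one of $13$, $17$, and $221 = 13 \cdot 17$ is a square in $\Q_p$. Indeed, $17$ is a square for $p \in \{2, 13\}$, and $13$ is a square for $p = 17$; for the other primes use the multiplicativity of the Legendre symbol. The remaining two numbers then lie in the same square class, say that of $c$. It follows that
$$ K_{f_1} \otimes \Q_p \simeq \Q_p^2 \times \big(\Q_p[x]/(x^2 - c)\big)^2 \simeq K_{f_2} \otimes \Q_p. $$
Thus the groups $\Gamma(\cM_{Y_{f_1}})$ and $\Gamma(\cM_{Y_{f_2}})$ have isomorphic profinite completions, and the integer $a$ of Theorem~\ref{thm:class.two} is the same for both. Only $f_2$ has a rational root, so their degrees of conjugacy growth differ by at least $2k$. Here $k \geq 7$ is arbitrary. \qed

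\end{document}
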